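\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[all]{xy}

\theoremstyle{definition}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\RP}{\mathbb{R}P}
\newcommand{\Th}{\mathrm{Th}}
\newcommand{\qqed}{\hfill\Box}

\title{The $2$-primary exponents of spheres and an unstable Kahn--Priddy theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We improve Selick's upper bound for the $2$-primary homotopy exponent of $S^{2n+1}$ by a factor which tends to infinity with $n$. We also show that the bound conjectured by Barratt and Mahowald holds after a number of suspensions which depends on $n$ but not on the stem. Both results follow from an unstable form of the Kahn--Priddy theorem. As an application, exponent bounds are obtained for complex and quaternionic projective spaces.
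\end{abstract}

\maketitle

\section{Introduction}

The homotopy groups of a finite complex can rarely be calculated in all degrees, but it is sometimes possible to bound the orders of all their torsion elements at once. The \emph{$p$-primary homotopy exponent} $\exp_p(X)$ is the least power of $p$ which annihilates the $p$-torsion in $\pi_*(X)$. The usual way to bound it is to break $X$, or its loop space, into pieces built from spheres. This was carried out for Lie groups by Davis and Theriault~\cite{DT}, and for compact symmetric spaces by Kaji, Ohsita and Theriault~\cite{KOT}. The answers are only as good as what is known about spheres. At odd primes $\exp_p(S^{2n+1})=p^n$ by~\cite{CMN,N,G}, and many of the bounds in~\cite{KOT} are consequently sharp.

At the prime $2$ the exponents of spheres are themselves unknown. Let
\[
\varphi(2n)=\begin{cases} n & n\equiv 0,3 \pmod 4\\ n+1 & n\equiv 1,2\pmod 4\end{cases}
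\]
be the number of integers $0<i\le 2n$ congruent to $0,1,2$ or $4$ modulo $8$. Barratt and Mahowald conjectured that $\exp_2(S^{2n+1})=2^{\varphi(2n)}$; see~\cite{Co}. James~\cite{J} proved the upper bound $4^n$ in 1957, and Selick~\cite{S} lowered it to $2^{\lceil 3n/2\rceil}$ in 1984. We know of no later improvement. In this paper we show that Selick's bound is not sharp for any $n\ge 11$, and that it exceeds the true exponent by an unbounded factor.

\begin{Thm}\label{main}
If $r\ge 0$ and $n+1\ge 4\cdot 3^r$, then
\[\exp_2(S^{2n+1})\le 2^{\lceil 3n/2\rceil-r}.\]
\end{Thm}

The reason is that an element whose order exceeds the conjectured bound cannot keep that order for long under suspension. It loses a factor of $2$ each time the dimension of the sphere is tripled.

\begin{Thm}\label{bounded}
Let $n,k\ge 1$ and let $y\in\pi_{2n+1+k}(S^{2n+1})$ satisfy $2^ey=0$. Then for each $r\geq 0$ the suspension of $y$ to the sphere of dimension $3^r(2n+2)-1$ is annihilated by $2^{\max(e-r,\,\varphi(2n))}$. In particular, if
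\[L=9^{\lfloor (n+1)/4\rfloor}(2n+2)-1,\]
then for every $k\ge 1$ the $2$-torsion in the image of $\pi_{2n+1+k}(S^{2n+1})\to\pi_{L+k}(S^L)$ is annihilated by $2^{\varphi(2n)}$.
\end{Thm}

Thus the Barratt--Mahowald bound holds after a number of suspensions which is independent of the stem. We do not prove the conjecture itself: Theorem~\ref{main} improves Selick's bound by a factor of the order of $n^{\log_3 2}$, and leaves the coefficient $3/2$ unchanged.

The key to our method is a formula
\begin{equation}\label{key}
E^{2N+2}y=2\,\theta(y)+\lambda\circ j(y)
\end{equation}
on $S^{3N+2}$, valid for every $y\in\pi_{N+k}(S^N)$ with $k\ge1$. Here $E$ is the suspension, $\theta$ and $j$ are homomorphisms, and $\lambda$ is the Kahn--Priddy map from a suspension of $\RP^{N-1}$. The second term has small order. The first is annihilated by $2^e$ as soon as $y$ is annihilated by $2^{e+1}$. The formula also gives a version of the Kahn--Priddy theorem~\cite{KP} which holds on a fixed sphere in all stems (Theorem~\ref{KP}).

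Stably, (\ref{key}) is the identity behind the proofs of the Kahn--Priddy theorem by Segal~\cite{Seg} and Crabb~\cite{Cr}. An unstable version, using configuration spaces, was given by Caruso, Cohen, May and Taylor~\cite{CCMT}. We derive (\ref{key}) from Crabb's geometric Hopf invariant~\cite{Cr,CR}, keeping track of the number of suspensions and of the sphere of origin. The new step is to combine it with the desuspension theorems of James and Selick.

The paper is organized as follows. In Section~\ref{sec:hopf} we define the Hopf invariant, and in Section~\ref{sec:transfer} we relate it to the transfer. In Section~\ref{sec:KP} we prove (\ref{key}) and the unstable Kahn--Priddy theorem. In Section~\ref{sec:exp} we deduce the exponent bounds. In Section~\ref{sec:limits} we examine the boundaries of the method.

\section{An equivariant Hopf invariant}\label{sec:hopf}

Let $V$ be a real inner product space of dimension $N\ge 2$. Write $S^V$ for its one-point compactification, $S(V)$ for its unit sphere and $P(V)$ for its projective space. Let $\Z/2$ act trivially on $V$, and let $\overline V$ be a copy of $V$ with the antipodal action. The isomorphism
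\[V\oplus V\to V\oplus\overline V,\qquad (x,x')\mapsto\Big(\frac{x+x'}2,\frac{x-x'}2\Big)\]
identifies $S^V\wedge S^V$, with the action which interchanges the factors, with $S^V\wedge S^{\overline V}$. It takes the diagonal to the fixed sphere $S^V$.

Let $F(V)$ be the space of pointed self-maps of $S^V$, and let $F'(V)$ be the space of pointed equivariant self-maps of $S^V\wedge S^{\overline V}$. Both are loop spaces, based at the constant map, and $\pi_kF(V)=\pi_{N+k}(S^N)$. Restriction to the fixed sphere gives a fibration
\begin{equation}\label{fib}
\Gamma(V)\longrightarrow F'(V)\longrightarrow F(V),
\end{equation}
which defines $\Gamma(V)$. There are pointed maps $a,b\colon F(V)\to F'(V)$ given by
\[a(f)=f\wedge 1_{S^{\overline V}},\qquad b(f)=f\wedge f,\]
where the second uses the identification above. Both are sections of~(\ref{fib}). Therefore, for $k\ge1$, the group $\pi_k\Gamma(V)$ is the kernel of $\pi_kF'(V)\to\pi_kF(V)$, and we obtain a homomorphism
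\[h=a_*-b_*\colon\pi_{N+k}(S^N)\longrightarrow\pi_k\Gamma(V).\]
Let $\rho\colon\pi_kF'(V)\to\pi_{2N+k}(S^{2N})$ be given by forgetting the action.

\begin{Lem}\label{forget}
If $k\geq 1$ and $y\in\pi_{N+k}(S^N)$, then $\rho(h(y))=E^Ny$.
\end{Lem}

\begin{proof}
By definition $\rho(a_*y)=E^Ny$. The class $\rho(b_*y)$ is represented by the composite
\[S^k\xrightarrow{\ \Delta\ }S^k\wedge S^k\xrightarrow{\,y\wedge y\,}F(V)\wedge F(V)\xrightarrow{\ \wedge\ }F(V\oplus V),\]
and the diagonal $\Delta$ is null homotopic since $k\ge1$.
\end{proof}

It will help to regard a point of $\Gamma(V)$ as a family of maps indexed by $P(V)$. Let $S^1$ be the one-point compactification of $(0,\infty)$, so that polar coordinates give $S^{\overline V}/S^0=S(\overline V)_+\wedge S^1$. For $f\in\Gamma(V)$ and a line $\ell\subset V$, define
\[f_\ell\colon S^1\wedge S^V\longrightarrow S^V\wedge S^{V\otimes\ell}\]
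as follows. Choose a unit vector $v\in\ell$, and if $f(x,sv)=(x',x'')$ put $f_\ell(s,x)=(x',x''\otimes v)$. This is defined on $S^1\wedge S^V$ because $f$ is constant on the fixed sphere. It does not depend on the choice of $v$ because $f$ is equivariant.

Say that a class in $\pi_k\Gamma(V)$ is \emph{supported on} a closed set $U\subset P(V)$ if it has a representative $u\colon S^k\to\Gamma(V)$ such that $u(z)_\ell$ is the constant map for all $z\in S^k$ and all $\ell\notin U$.

\begin{Lem}\label{support}
Let $V=V_0\oplus W$ with $\dim V_0\geq 2$, and suppose that $y\in\pi_kF(V)$ is the suspension of a class $y_0\in\pi_kF(V_0)$. Then $h(y)$ is supported on
\[U=\{[v_0+w]\in P(V) : |v_0|\ge|w|\},\]
which deformation retracts onto $P(V_0)$.
\end{Lem}

\begin{proof}
Let $u_0\colon S^k\to\Gamma(V_0)$ represent $h(y_0)$. Let $c_0$ be a radial self-map of $S^{\overline{V_0}}$ which collapses the unit disc to $0$. Let $c_1$ be a radial self-map of $S^{\overline W}$ which collapses the complement of the open unit disc to $\infty$. We choose both to be equivariantly homotopic to the identity. Put
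\[u(z)=\big(u_0(z)\circ(1_{S^{V_0}}\wedge c_0)\big)\wedge(1_{S^W}\wedge c_1).\]
The maps $a$ and $b$ take suspension by $S^W$ to suspension by $S^W\wedge S^{\overline W}$. So $u$ represents $a_*y-b_*y$ in $\pi_kF'(V)$.

A point whose $\overline V$-coordinate is $v_0+w$ is sent to the basepoint by $u(z)$ unless $|v_0|>1>|w|$. Thus $u$ takes its values in $\Gamma(V)$, and $u(z)_\ell$ is constant for $\ell\notin U$. As $\pi_k\Gamma(V)\to\pi_kF'(V)$ is injective, $u$ represents $h(y)$. The deformation retraction is given by shrinking $w$ to $0$.
\end{proof}

\section{Identifying the transfer}\label{sec:transfer}

The next step is to convert classes in $\pi_k\Gamma(V)$ into homotopy classes of a suspension of $P=P(V)$. Write $\Th(\zeta)$ for the Thom space of a vector bundle $\zeta$, and let $\xi$ be the tautological line bundle over $P$.

The total space of $\xi$ is a manifold of dimension $N$, so by Whitney's theorem it embeds in $\R^{2N}$. Let $\nu$ be the normal bundle of the resulting embedding of $P$. It has rank $N+1$ and contains $\xi$ as a summand. There is a Pontryagin--Thom collapse $S^{2N}\to\Th(\nu)$. The standard isomorphism $TP\oplus\R\cong V\otimes\xi$ gives a trivialization
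\[\alpha\colon\nu\oplus(V\otimes\xi)\cong\R^{2N+1}.\]
For $f\in\Gamma(V)$ let $w(f)$ be the composite
\[S^{2N}\wedge S^1\wedge S^V\longrightarrow\Th(\nu)\wedge S^1\wedge S^V\longrightarrow\Th\big(\nu\oplus V\oplus (V\otimes\xi)\big)\cong\Sigma^{3N+1}P_+,\]
where the second map is $1\wedge f_\ell$ over the point $\ell$, and the homeomorphism is given by $\alpha$. This defines a pointed map $\Gamma(V)\to\Omega^{3N+1}\Sigma^{3N+1}P_+$, and hence a homomorphism
\[w\colon\pi_k\Gamma(V)\longrightarrow\pi_{3N+1+k}(\Sigma^{3N+1}P_+).\]
Observe that if $u$ is supported on $U$, then $w(u)$ factors through $\Sigma^{3N+1}U_+$.

Let $q\colon S(V)\to P$ be the double cover. The formula $(v,sv)\mapsto e^sv$ defines an open embedding of $q^*\xi$ in $\xi$ which covers $q$. So for every bundle $\zeta=\xi\oplus\zeta'$ over $P$ there is a collapse map
\[c\colon\Th(\zeta)\longrightarrow\Th(q^*\zeta).\]
Take $\zeta=\nu\oplus V\oplus(V\otimes\xi)$, using the summand $\xi$ of $\nu$. The trivialization $\alpha$ and its pullback to $S(V)$ give a composite
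\[t\colon\Sigma^{3N+1}P_+\xrightarrow{\ c\ }\Sigma^{3N+1}S(V)_+\longrightarrow S^{3N+1},\]
where the second map collapses $S(V)$ to a point. Along the zero section, the derivative of the embedding in the direction of the fibres is the identity. Thus $c$ is the usual transfer of the double cover. In particular, $t$ has degree $2$ on the sphere corresponding to a point of $P$.

\begin{Lem}\label{transfer}
For $u\in\pi_k\Gamma(V)$ we have $t\circ w(u)=\pm E^{N+1}\rho(u)$, where the sign does not depend on $u$.
\end{Lem}

\begin{proof}
Over $S(V)$ the bundle $q^*\xi$ is trivialized by the section $v\mapsto v$. The map $c$ changes only the $\nu$-coordinate, while the maps $1\wedge f_\ell$ leave that coordinate alone. So for $f\in\Gamma(V)$ there is a strictly commutative diagram
\[\xymatrix{
\Th(\nu)\wedge S^1\wedge S^V\ar[r]\ar[d]^{c\wedge1} & \Th\big(\nu\oplus V\oplus(V\otimes\xi)\big)\ar[d]^{c}\\
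\Th(q^*\nu)\wedge S^1\wedge S^V\ar[r] & \Th(q^*\nu\oplus V\oplus V).}\]
The lower map is induced by $f$, regarded as a map
\[\hat f\colon S(V)_+\wedge S^1\wedge S^V\to S^V\wedge S^V.\]

Consider the trivialization $q^*\alpha\colon q^*\nu\oplus V\cong\R^{2N+1}$. Its restriction to $V$ is a map from the $(N-1)$-sphere $S(V)$ to the space of $N$-frames in $\R^{2N+1}$, which is $N$-connected. Hence, after identifying $\R^{2N+1}$ with $\R^{N+1}\oplus V$, the trivialization $q^*\alpha$ is homotopic to $\beta\oplus1_V$ for some trivialization $\beta\colon q^*\nu\cong\R^{N+1}$. This homotopy does not involve $f$. Therefore $t\circ w(f)$ is homotopic, continuously in $f$, to the composite
\begin{equation}\label{composite}
S^{2N}\wedge S^1\wedge S^V\xrightarrow{\,\gamma\wedge1\wedge 1\,}S^{N+1}\wedge S(V)_+\wedge S^1\wedge S^V\xrightarrow{\,1\wedge\hat f\,}S^{N+1}\wedge S^V\wedge S^V,
\end{equation}
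where $\gamma$ is the composite
\[S^{2N}\longrightarrow\Th(\nu)\xrightarrow{\ c\ }\Th(q^*\nu)\xrightarrow{\ \beta\ }S^{N+1}\wedge S(V)_+.\]

It remains to identify $\gamma$. It is the Pontryagin--Thom map of the embedding $S(V)\subset\xi\subset\nu\subset\R^{2N}$ with normal framing $\beta$. Shrinking the radius of the sphere bundle $S(V)\subset\xi$ to zero shows that the isomorphism $TS(V)\oplus q^*\nu\cong\R^{2N}$ given by this embedding is homotopic to the pullback of $TP\oplus\nu\cong\R^{2N}$. By the choice of $\beta$, the corresponding stable tangential framing is then the pullback of $TP\oplus\R\cong V\otimes\xi$. This is the standard framing $TS(V)\oplus\R\cong V$.

The quotient map $\kappa\colon S^V\to S^V/S^0=S(V)_+\wedge S^1$ is the Pontryagin--Thom map of $S(V)\subset V$, which has the same stable framing. So the two maps
\[\gamma\wedge1,\ 1\wedge\kappa\colon S^{2N+1}\longrightarrow S^{N+1}\wedge S(V)_+\wedge S^1\]
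are stably homotopic up to sign. Their target is $(N+1)$-connected, so by the Freudenthal theorem they are homotopic up to sign. Finally, $\hat f\circ(\kappa\wedge1)$ is the map $f$ with the action forgotten. Thus the family of composites~(\ref{composite}), as $f$ runs over a representative of $u$, represents $\pm E^{N+1}\rho(u)$.
\end{proof}

\section{An unstable Kahn--Priddy theorem}\label{sec:KP}

Let $\epsilon\colon\RP^d_+\to S^0$ and $\pi\colon\RP^d_+\to\RP^d$ be the evident maps. They give a stable splitting of $\RP^d_+$. So the stable transfer $\RP^d_+\to S^0$ can be written uniquely as $2\epsilon+\lambda\circ\pi$. The stable map $\lambda\colon\RP^d\to S^0$ is the \emph{Kahn--Priddy map}, and it is compatible with the inclusions of projective spaces. For $L\ge d+2$ it is represented by a map $\Sigma^L\RP^d\to S^L$, unique up to homotopy, which we also call $\lambda$. We need the following calculation.

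\begin{Thm}[Toda~\cite{T}]\label{Toda}
The stable class of the identity map of $\RP^{2n}$ has order $2^{\varphi(2n)}$.~$\qqed$
\end{Thm}

\begin{Prop}\label{formula}
Let $N\ge2$, $k\ge1$ and $L=3N+2$. There are homomorphisms
\[\theta\colon\pi_{N+k}(S^N)\to\pi_{L+k}(S^L),\qquad j\colon\pi_{N+k}(S^N)\to\pi_{L+k}(\Sigma^L\RP^{N-1})\]
with the following properties:
\begin{itemize}
\item[(a)] $E^{L-N}y=2\,\theta(y)+\lambda\circ j(y)$ for all $y$;
\item[(b)] if $y$ is the suspension of a class on $S^{2n+1}$, where $3\le 2n+1\le N$, then $\lambda\circ j(y)$ is annihilated by $2^{\varphi(2n)}$.
\end{itemize}
\end{Prop}

\begin{proof}
Take $V=\R^N$. By Lemmas~\ref{forget} and~\ref{transfer}, for one choice of sign the homomorphism $g=\pm w\circ h$ satisfies
\[t\circ g(y)=E^{2N+1}y.\]
The map $t\colon\Sigma^{3N+1}P_+\to S^{3N+1}$ is in the stable range, so $t\simeq2\epsilon+\lambda\circ\pi$. Define
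\[\theta(y)=E(\epsilon\circ g(y)),\qquad j(y)=E(\pi\circ g(y)).\]
These are homomorphisms. Since $Eg(y)$ is a suspension, precomposition with it preserves sums. Suspending the equation $t\circ g(y)=E^{2N+1}y$ therefore gives part~(a).

For part~(b), Lemma~\ref{support} implies that $g(y)$ factors up to homotopy through $\Sigma^{3N+1}\RP^{2n}_+$. So $\lambda\circ j(y)=\lambda'\circ Ez$, where $\lambda'$ is the restriction of $\lambda$ to $\Sigma^L\RP^{2n}$ and $z\in\pi_{L-1+k}(\Sigma^{L-1}\RP^{2n})$. As $\lambda'$ is in the stable range, Theorem~\ref{Toda} gives $2^{\varphi(2n)}\lambda'=0$. Hence
\[2^{\varphi(2n)}(\lambda'\circ Ez)=(2^{\varphi(2n)}\lambda')\circ Ez=0.\qedhere\]
\end{proof}

The following consequence is the one used to bound exponents.

\begin{Cor}\label{halving}
Let $k\ge1$ and $3\le 2n+1\le N$, and let $y\in\pi_{N+k}(S^N)$ be the suspension of a class on $S^{2n+1}$. If $e\ge\varphi(2n)$ and $2^{e+1}y=0$, then $2^eE^{2N+2}y=0$ on $S^{3N+2}$.
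\end{Cor}

\begin{proof}
By Proposition~\ref{formula},
\[2^eE^{2N+2}y=2^{e+1}\theta(y)+2^e(\lambda\circ j(y))=\theta(2^{e+1}y)=0.\qedhere\]
\end{proof}

Iterating the formula gives a Kahn--Priddy theorem in which neither the sphere nor the projective space depends on the stem.

\begin{Thm}\label{KP}
Let $N\ge2$ and $k,e\ge1$, and let $y\in\pi_{N+k}(S^N)$ satisfy $2^ey=0$. Put $L=3^e(N+1)-1$ and $d=3^{e-1}(N+1)-2$. Then $E^{L-N}y$ is in the image of
\[\lambda_*\colon\pi_{L+k}(\Sigma^L\RP^d)\longrightarrow\pi_{L+k}(S^L).\]
\end{Thm}

\begin{proof}
Let $N_i=3^i(N+1)-1$, so that $N_{i+1}=3N_i+2$. Define $y_i\in\pi_{N_i+k}(S^{N_i})$ by $y_0=y$ and $y_{i+1}=\theta(y_i)$. As each $\theta$ is a homomorphism, $2^ey_e=0$. Apply Proposition~\ref{formula}~(a) to $y_0,\dots,y_{e-1}$ and suspend the results to $S^{N_e}=S^L$. We obtain
\[E^{L-N}y=2^ey_e+\sum_{i=0}^{e-1}2^i\,E^{L-N_{i+1}}\big(\lambda\circ j(y_i)\big).\]
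The first term is zero. The others are in the image of $\lambda_*$, because $N_i-1\le d$ for $i<e$.
\end{proof}

\section{Exponents}\label{sec:exp}

From now on all homotopy groups are localized at $2$, and $k\ge1$. We use the desuspension theorems of James and Selick. See also Richter~\cite{R} for a geometric form of part~(b).

\begin{Thm}[James~\cite{J}, Selick~\cite{S}]\label{JS}
Let $n\ge1$ and $x\in\pi_{2n+1+k}(S^{2n+1})$. Then:
\begin{itemize}
\item[(a)] $4x$ is the double suspension of a class in $\pi_{2n-1+k}(S^{2n-1})$;
\item[(b)] if $n$ is even, then so is $2x$.~$\qqed$
\end{itemize}
\end{Thm}

Let $s(n)=\lceil3n/2\rceil$. The difference $s(n)-s(n-1)$ is $2$ if $n$ is odd and $1$ if $n$ is even. So repeated use of Theorem~\ref{JS}, together with $\pi_{1+k}(S^1)=0$, gives the following.

\begin{Cor}\label{compress}
If $0\le m\le n$ and $x\in\pi_{2n+1+k}(S^{2n+1})$, then $2^{s(n)-s(m)}x$ is the suspension of a class on $S^{2m+1}$. In particular, $2^{s(n)}x=0$.~$\qqed$
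\end{Cor}

Checking the four residues of $n$ modulo $4$ shows that
\begin{equation}\label{gap}
s(n)-\varphi(2n)=2\lfloor(n+1)/4\rfloor.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{bounded}]
Let $N_r=3^r(2n+2)-1$, let $y_r$ be the suspension of $y$ to $S^{N_r}$, and let $e_r=\max(e-r,\varphi(2n))$. We show by induction that $2^{e_r}y_r=0$, the case $r=0$ being given. If $e_r=\varphi(2n)$ then $e_{r+1}=e_r$ and the inductive step is immediate. Otherwise $e_{r+1}=e_r-1\ge\varphi(2n)$. As $N_{r+1}=3N_r+2$, Corollary~\ref{halving} then gives $2^{e_{r+1}}y_{r+1}=0$.

For the last assertion, Corollary~\ref{compress} lets us take $e=s(n)$. By~(\ref{gap}), $e_r=\varphi(2n)$ when $r=2\lfloor(n+1)/4\rfloor$, and in this case $N_r=L$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $n_r=4\cdot3^r-1$. We show by induction on $r$ that $2^{s(n)-r}$ annihilates $\pi_{2n+1+k}(S^{2n+1})$ for all $n\ge n_r$ and all $k\ge1$. The case $r=0$ is Corollary~\ref{compress}.

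Assume the statement holds for $r$. Write $m=n_r$, let $n\ge n_{r+1}$, and let $x\in\pi_{2n+1+k}(S^{2n+1})$. By Corollary~\ref{compress} there is a class $y\in\pi_{2m+1+k}(S^{2m+1})$ with
\[2^{s(n)-s(m)}x=E^{2n-2m}y.\]
Put $e=s(m)-r-1$. By the inductive hypothesis $2^{e+1}y=0$. By~(\ref{gap}) we have $s(m)-\varphi(2m)=2\cdot3^r\ge r+1$, so $e\ge\varphi(2m)$. Corollary~\ref{halving} therefore implies that $2^ey$ suspends to zero on the sphere of dimension
\[3(2m+1)+2=2n_{r+1}+1\le2n+1.\]
Hence $2^{s(n)-r-1}x=2^eE^{2n-2m}y=0$.
\end{proof}

Notice also that Corollary~\ref{compress} lets us take $e=s(n)$ in Theorem~\ref{KP}. So all the $2$-torsion in $\pi_*(S^{2n+1})$ factors, after a fixed number of suspensions, through a single map $\Sigma^L\RP^d\to S^L$.

As in~\cite{KOT}, bounds for spheres pass to symmetric spaces by way of loop space decompositions. The Hopf fibrations give integral homotopy equivalences
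\[\Omega\mathbb{C}P^n\simeq S^1\times\Omega S^{2n+1},\qquad\Omega\mathbb{H}P^n\simeq S^3\times\Omega S^{4n+3}.\]
Since $s(2n+1)=3n+2$ and $\exp_2(S^3)\le 4$, Theorem~\ref{main} implies the following.

\begin{Cor}
For $r\ge0$ there are exponent bounds:
\[
\begin{array}{|c|c||c|c|}
\hline
\text{Type} & G/H & \text{Range} & \exp_2(G/H)\\ \hline
AIII & \mathbb{C}P^n & n+1\ge4\cdot3^r & \le2^{\lceil3n/2\rceil-r}\\ \hline
CII & \mathbb{H}P^n & n+1\ge2\cdot3^r & \le2^{3n+2-r}\\ \hline
\end{array}
\]
$\qqed$
\end{Cor}

\section{Limitations and extensions of the method}\label{sec:limits}

The power of $2$ in the last assertion of Theorem~\ref{bounded} cannot be lowered in general. When $n\equiv0,3\pmod4$, Mahowald's calculation of spheres of origin~\cite{M} gives elements of order $2^{\varphi(2n)}$ in the stable image of $J$ which desuspend to $S^{2n+1}$. For example, Theorem~\ref{bounded} says that the $2$-torsion in $\pi_*(S^7)$ is annihilated by $16$ on $S^{23}$ and by $8$ on $S^{71}$, while the class $\sigma'\in\pi_{14}(S^7)$ has order $8$ on every larger sphere.

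What limits Theorem~\ref{main} is the number of suspensions. The proof of Corollary~\ref{halving} applies $\theta$ on the sphere where $2^{e+1}y$ vanishes, so each factor of $2$ gained triples the dimension. A linear bound would change the leading coefficient. Indeed, suppose there were an integer $c$ such that, for every $m$, $2^{\varphi(2m)}$ annihilates the image of the torsion of $\pi_*(S^{2m+1})$ on $S^{2cm+1}$. Taking $m=\lfloor n/c\rfloor$ in Corollary~\ref{compress} would give
\[\log_2\exp_2(S^{2n+1})\le\Big(\frac32-\frac1{2c}\Big)n+O(1).\]
The case $c=1$ of the hypothesis is the upper bound in the Barratt--Mahowald conjecture. We do not know whether any such $c$ exists.

\begin{thebibliography}{CCMT}

\bibitem[CCMT]{CCMT} J. Caruso, F.R. Cohen, J.P. May and L.R. Taylor, James maps, Segal maps, and the Kahn--Priddy theorem, \emph{Trans. Amer. Math. Soc.} \textbf{281} (1984), 243--283.

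\bibitem[Co]{Co} F.R. Cohen, A course in some aspects of classical homotopy theory, \emph{Algebraic topology (Seattle, 1985)}, Lecture Notes in Math. \textbf{1286}, Springer, 1987, 1--92.

\bibitem[CMN]{CMN} F.R. Cohen, J.C. Moore and J.A. Neisendorfer, The double suspension and exponents of the homotopy groups of spheres, \emph{Ann. of Math.} \textbf{110} (1979), 549--565.

\bibitem[Cr]{Cr} M.C. Crabb, \emph{$\Z/2$-homotopy theory}, London Math. Soc. Lecture Note Ser. \textbf{44}, Cambridge Univ. Press, 1980.

\bibitem[CR]{CR} M.C. Crabb and A. Ranicki, \emph{The geometric Hopf invariant and surgery theory}, Springer Monographs in Mathematics, 2017.

\bibitem[DT]{DT} D.M. Davis and S.D. Theriault, Odd-primary homotopy exponents of compact simple Lie groups, \emph{Geom. Topol. Monogr.} \textbf{13} (2008), 195--201.

\bibitem[G]{G} B. Gray, On the sphere of origin of infinite families in the homotopy groups of spheres, \emph{Topology} \textbf{8} (1969), 219--232.

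\bibitem[J]{J} I.M. James, On the suspension sequence, \emph{Ann. of Math.} \textbf{65} (1957), 74--107.

\bibitem[KP]{KP} D.S. Kahn and S.B. Priddy, Applications of the transfer to stable homotopy theory, \emph{Bull. Amer. Math. Soc.} \textbf{78} (1972), 981--987.

\bibitem[KOT]{KOT} S. Kaji, A. Ohsita and S. Theriault, Mod $p$ decompositions of the loop spaces of compact symmetric spaces, arXiv:1409.7958.

\bibitem[M]{M} M. Mahowald, The image of $J$ in the $EHP$ sequence, \emph{Ann. of Math.} \textbf{116} (1982), 65--112.

\bibitem[N]{N} J.A. Neisendorfer, $3$-primary exponents, \emph{Math. Proc. Cambridge Philos. Soc.} \textbf{90} (1981), 63--83.

\bibitem[R]{R} W. Richter, The $H$-space squaring map on $\Omega^3S^{4n+1}$ factors through the double suspension, \emph{Proc. Amer. Math. Soc.} \textbf{123} (1995), 3889--3900.

\bibitem[Seg]{Seg} G. Segal, Operations in stable homotopy theory, \emph{New developments in topology}, London Math. Soc. Lecture Note Ser. \textbf{11}, Cambridge Univ. Press, 1974, 105--110.

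\bibitem[Sel]{S} P. Selick, $2$-primary exponents for the homotopy groups of spheres, \emph{Topology} \textbf{23} (1984), 97--99.

\bibitem[T]{T} H. Toda, Order of the identity class of a suspension space, \emph{Ann. of Math.} \textbf{78} (1963), 300--325.

\end{thebibliography}

\end{document}
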